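\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,palatino,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Inf}{Inf}
\allowdisplaybreaks

\title{Chernoff Bounds and a KKL Theorem for\\ Spectrally Independent Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a weighted simplicial complex in which every link of co-dimension $k$ is an $O(1/k)$-(one-sided) spectral expander. We prove that it satisfies the Chernoff bound, reverse hypercontractivity, and the sharp form of Bourgain's KKL-type theorem for small sets: a set that keeps an $e^{-K}$ fraction of its mass under noise has density $e^{-O(K)}$ in the link of a face with $O(K)$ vertices. The constants depend on neither the dimension nor the weights. Earlier dimension-free KKL theorems for high dimensional expanders needed expansion exponentially small in the dimension, and we show that the rate $1/k$ cannot be relaxed. The results apply to all complexes that meet the trickle down condition, to bounded degree coset complexes over a fixed field, to matroids, and to spectrally independent spin systems of any degree.
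\end{abstract}

\section{Introduction}

A simplicial complex $X$ is a finite family of sets, its \emph{faces}, that is closed under taking subsets. We assume that every maximal face, or \emph{facet}, has exactly $d$ vertices. We index faces by size, so $X(j)$ is the set of faces with $j$ vertices, and the \emph{co-dimension} of $\tau$ is $d-|\tau|$. A weighted complex $(X,\pi)$ comes with a distribution $\pi$ of full support on $X(d)$. The \emph{link} $(X_\tau,\pi_\tau)$ is the weighted complex given by the law of $\sigma\setminus\tau$, where $\sigma\sim\pi$ is conditioned to contain $\tau$. Its \emph{1-skeleton} is the graph in which $\{u,v\}$ has weight $\P_{\sigma\sim\pi_\tau}[u,v\in\sigma]$.

\begin{definition}[Spectral Independence \cite{ALO20}]
For $2\le k\le d$, let $\gamma_k$ be the least nonnegative number that bounds the second eigenvalue of the random walk on the 1-skeleton of every link of co-dimension $k$. The complex is \emph{$\eta$-spectrally independent} if $\gamma_k\le \frac{\eta}{k-1}$ for all $k$. Throughout, $\kappa=1+\eta$.
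\end{definition}

This is the kind of expansion that trickle down theorems deliver. It holds for the dense complexes that arise in sampling \cite{ALOV19,ALO20,CLV21}. Abdolazimi and Oveis Gharan \cite{AO23} showed that it also holds for the sparse complexes of \cite{KO18,OP22}, over a field whose size does not grow with $d$.

A main reason to study such complexes is the hope that they can replace product spaces. We ask which of the basic inequalities on product spaces they inherit. For $f:X(d)\to\R$ and a face $\tau$, write
\[
f(\tau)=\E_{\sigma\sim\pi}[f(\sigma)\mid\tau\subseteq\sigma],
\]
and write $\pi(A\mid\tau)$ for this quantity when $f=\one_A$. Let $\pi_j$ be the law of a uniformly random $j$-subset of $\sigma\sim\pi$. The \emph{total influence} of $w:X(j)\to\R$ is
\[
\Inf(w)=j\cdot\E_{\tau\sim\pi_{j-1}}\Var_{v}\,w(\tau\cup v),
\]
where $v$ is a uniformly random vertex of a sample from $\pi_\tau$. The \emph{noise operator} $T_t$ keeps each vertex of a facet independently with probability $t$, and then draws a facet from $\pi$ conditioned on containing the kept vertices. For product measures these are the usual notions. There, the theorem of Kahn, Kalai and Linial \cite{KKL88} has the following counterpart for small sets. It is due to Bourgain, and the optimal parameters are due to Keevash, Lifshitz, Long and Minzer.

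\begin{theorem}[\cite{Bou99,KLLM24}]\label{thm:bourgain}
Let $\pi$ be the $p$-biased measure on $\{0,1\}^d$, viewed as a complete $d$-partite complex, and let $K\ge1$. If $A\neq\emptyset$ and $\Inf(\one_A)\le K\pi(A)$, then $\pi(A\mid\tau)\ge e^{-O(K)}$ for some face $\tau$ with $|\tau|=O(K)$.
\end{theorem}

Statements of this form are called KKL theorems in the literature on high dimensional expanders. They were first proved by Bafna, Hopkins, Kaufman and Lovett \cite{BHKL22} and by Gur, Lifshitz and Liu \cite{GLL22}; see also \cite{Hop25}. Dikstein and Hopkins \cite{DH24} proved Chernoff bounds, optimal sampling bounds and reverse hypercontractivity for sufficiently strong expanders.

Two gaps separate this theory from spectral independence. (i) The KKL theorems above compare the complex to a product space term by term. They need two-sided or partite expansion that is exponentially small in the dimension. Hopkins \cite{Hop26} recently studied how far this can be relaxed. To our knowledge, no dimension-free theorem was known even for expansion $1/\mathrm{poly}(d)$. (ii) Eigenvalue bounds by themselves were only known to give sub-exponential tails \cite{DH24}. Gaussian tails at this level of expansion needed more: marginals bounded away from zero \cite{CLV21}, expansion under all external fields \cite{AJKPV22}, or bounded total variation influences \cite{KKS22}.

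In this paper we close both gaps. Spectral independence alone suffices, with arbitrary weights and with no partite structure.

\subsection{Main Contribution}

We begin with concentration. Let $p(v)=\P_{\sigma\sim\pi}[v\in\sigma]$.

\begin{theorem}[Chernoff Bound]\label{thm:chernoff}
Let $(X,\pi)$ be $\eta$-spectrally independent, let $g:X(1)\to[-1,1]$, and put $\ell(\sigma)=\sum_{v\in\sigma}g(v)$. For every $s>0$,
\[
\P\big[|\ell-\E\ell|\ge s\big]\le 2\exp\left(-\frac{1}{1280\kappa}\min\left\{\frac{s^2}{\sum_vp(v)g(v)^2},\,s\right\}\right).
\]
\end{theorem}

\begin{theorem}[Sampling and Reverse Hypercontractivity]\label{thm:reverse}
Let $(X,\pi)$ be $\eta$-spectrally independent.
\begin{enumerate}[label=(\alph*)]
\item Let $1\le i\le d$ and $g:X(i)\to[0,1]$, and let $\bar g(\sigma)$ be the average of $g$ over the $i$-subsets of a facet $\sigma$. Then $\P[|\bar g-\E\bar g|\ge\epsilon]\le 6\exp\big(-\frac{\epsilon^2d}{1600\kappa i}\big)$ for all $\epsilon>0$.
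\item For all $f,g:X(d)\to[0,1]$ and $0\le t<1$, we have $\ip{f}{T_tg}\ge(\E f\cdot\E g)^{a}$, where $a=(1-t)^{-1600\kappa}$.
\end{enumerate}
\end{theorem}

We turn to the KKL theorem and first state two special cases. The first assumes only the hypothesis of Oppenheim's trickle down theorem.

\begin{theorem}\label{thm:td}
Suppose that every link of co-dimension at least $2$ has a connected 1-skeleton, and that $\gamma_2\le\frac{1-\delta}{d-1}$ for some $0<\delta\le1$. If $A\subseteq X(d)$ is nonempty and $\Inf(\one_A)\le K\pi(A)$, then there is a face $\tau$ with
\[
|\tau|\le 4K/\delta\qquad\text{and}\qquad \pi(A\mid\tau)\ge\exp(-10^6K/\delta^2).
\]
\end{theorem}

The second holds for every spectrally independent complex.

\begin{theorem}[Small Set Expansion]\label{thm:sse}
For all $\eta\ge0$ and $0\le t<1$ there is $C=C(\eta,t)$ with the following property. Let $(X,\pi)$ be $\eta$-spectrally independent and $K\ge1$. If $f:X(d)\to[0,1]$ is nonzero and $\ip{f}{T_tf}\ge e^{-K}\E f$, then $f(\tau)\ge e^{-CK}$ for some face $\tau$ with $|\tau|\le CK$.
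\end{theorem}

Both follow from our main theorem. For $0\le k\le d$ define
\[
\Gamma_k=\prod_{i=d-k+2}^{d}\frac1{1-\gamma_i}.
\]

\begin{theorem}[Main]\label{thm:main}
Let $(X,\pi)$ be $\eta$-spectrally independent, let $f:X(d)\to[0,1]$, and suppose $\Gamma_k<\infty$. Let $w:X(k)\to\R$ vanish wherever $f$ does, and assume
\[
\E_{\pi_k}w^2=1\qquad\text{and}\qquad \Inf(w)+\E_{\tau\sim\pi_k}\Big[w(\tau)^2\log\frac1{f(\tau)}\Big]\le K .
\]
Then there is a face $\tau$ with $|\tau|\le4\Gamma_kK$ and $f(\tau)\ge\exp(-10^6\kappa\Gamma_kK)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:td}]
Put $a_k=d-1-(k-2)(1-\delta)$. The trickle down theorem \cite{Opp18} states that, under our hypotheses, $\gamma_k\le(1-\delta)/a_k$ for $2\le k\le d$. Since $a_k\ge\delta(d-1)$, we may take $\kappa=1/\delta$. Since $1-\gamma_k\ge a_{k+1}/a_k$, we have $\Gamma_d\le a_2/a_{d+1}=1/\delta$. Apply Theorem \ref{thm:main} with $k=d$, $f=\one_A$ and $w=\one_A/\sqrt{\pi(A)}$.
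\end{proof}

We record two more consequences. One is a hypercontractive inequality for functions that are not concentrated on small links. The other covers top-level influences when $\Gamma_d$ is unbounded.

\begin{corollary}[Global Hypercontractivity]\label{cor:hyper}
For all $\eta\ge0$, $0\le t<1$ and $R\ge1$ there are $q>2$ and $C$ such that, on every $\eta$-spectrally independent complex, every $f:X(d)\to\R$ satisfies
\[
\|T_tf\|_q^q\le C\,\|f\|_2^2\cdot\Big(\max_{\tau\in X}R^{-|\tau|}\,\E[f^2\mid\tau\subseteq\sigma]^{1/2}\Big)^{q-2}.
\]
\end{corollary}

\begin{corollary}\label{cor:gap}
Let $\kappa\ge1$, and suppose that $\Var(g)\le\kappa\Inf(g)$ for every function $g$ on the facets of every link. Equivalently, the down-up walk has spectral gap at least $\frac1{\kappa k}$ in each link of co-dimension $k$. If $K\ge1$, $A\ne\emptyset$ and $\Inf(\one_A)\le K\pi(A)$, then $\pi(A\mid\tau)\ge e^{-m}$ for some $\tau$ with $|\tau|\le m$, where $m=O_\kappa(K^{2\kappa-1})$.
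\end{corollary}

\begin{remark}
The dependence on $K$ in Theorem \ref{thm:td} is optimal already for product measures \cite{KLLM24}. We do not know whether $m$ can be made linear in $K$ in Corollary \ref{cor:gap}. Like Theorem \ref{thm:bourgain}, these results concern sets of small measure, and we do not prove a junta theorem for balanced functions. Numerical constants are not optimized.
\end{remark}

\paragraph{Applications to Matroids and Graph Coloring.}
The complex of a matroid, with the uniform distribution on bases, has $\gamma_k=0$ for all $k$ \cite{ALOV19}. So $\Gamma_d=1$, and Theorem \ref{thm:bourgain} holds for families of bases of any matroid, with $|\tau|\le4K$. For proper colorings of graphs of large maximum degree $\Delta$ with at least $(1+1/e+\epsilon)\Delta$ colors, Yang \cite{Yan26} obtains the hypothesis of Corollary \ref{cor:gap} with $\kappa$ depending only on $\epsilon$. Theorems \ref{thm:chernoff}, \ref{thm:reverse} and \ref{thm:sse} and both corollaries therefore hold there, with constants independent of $\Delta$ and of the number of colors.

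\paragraph{Applications to Sparse Complexes.}
By \cite{AO23}, the Kaufman--Oppenheim complexes \cite{KO18} over a field of size $p\ge193$ are $O(1/\sqrt p)$-spectrally independent in every dimension. The same is true of the complexes of O'Donnell and Pratt \cite{OP22} for $p\ge729$. Theorems \ref{thm:chernoff}, \ref{thm:reverse} and \ref{thm:sse} thus hold for these bounded degree families with $p$ fixed and $d\to\infty$, whereas exponentially small expansion asks for $p=2^{\Omega(d)}$. They also apply to every partite complex that meets the more general criterion of Leake and Oveis Gharan \cite{LO25}.

\subsection{Proof Overview}

Eigenvalue bounds control the effect of conditioning on a \emph{typical} vertex. A rare vertex can change the measure drastically, and in a sparse complex every vertex is rare. This defeats martingale proofs of concentration. We use a maximum principle instead. Take the test function that violates the desired moment generating function bound by the largest amount. Its optimality conditions say exactly how the generating function changes when we pass to a link. Spectral independence then yields a link in which the violation is larger still, which is impossible by induction on $d$.

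The dual of this bound says that the squared \emph{Hellinger} distance between the vertex marginals of any $\nu$ and those of $\pi$ is $O(\KL(\nu\|\pi)/d)$. This relaxes the entropic independence of \cite{AJKPV22}, which fails for sparse complexes.

For the main theorem we use no Fourier decomposition. On each level $X(j)$ we consider the down-up Laplacian plus the potential $\beta\log(1/f)$, and we follow its least eigenvalue as $j$ decreases. Averaging the ground state down one level gives a test function there. A known Garland-type identity \cite{KO20,AL20} controls its Dirichlet form, and the Hellinger bound controls the change in the potential. The errors are summable, so the eigenvalue is still $O(K)$ at level $O(K)$. Hence the potential is $O(K)$ at some face of that level. The argument is similar in spirit to Almgren's monotonicity of frequency for harmonic functions.

\section{Preliminaries}

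Logarithms are natural. Inner products and norms of functions on $X(j)$ are taken with respect to $\pi_j$. We write $\tau v$ for $\tau\cup\{v\}$.

\subsection{Information Inequalities}

\begin{fact}\label{fact:info}
Let $\nu,\mu$ be distributions on a finite set, where $\mu$ has full support. For every function $\ell$ we have $\E_\nu\ell\le\KL(\nu\|\mu)+\log\E_\mu e^{\ell}$. Moreover, $d_{TV}(\nu,\mu)^2\le2\big(1-\E_\mu\sqrt{\nu/\mu}\big)$.
\end{fact}

\subsection{Simplicial Complexes}

Links of an $\eta$-spectrally independent complex are $\eta$-spectrally independent. Let $p_\tau(v)=\P_{\sigma\sim\pi_\tau}[v\in\sigma]$, so that $\sum_vp_\tau(v)=d-|\tau|$. For functions on vertices put $\ip gh_*=\sum_vp(v)g_vh_v$ and $\|g\|_*^2=\ip gg_*$, and define
\[
(\Psi g)_v=\sum_up_{\{v\}}(u)g_u-\sum_up(u)g_u .
\]

\begin{lemma}\label{lem:psi}
If $(X,\pi)$ is $\eta$-spectrally independent, then for all $g$,
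\[
\ip g{\Psi g}_*\le\eta\|g\|_*^2,\qquad\|(I+\Psi)g\|_*\le\kappa\|g\|_*,\qquad\ip{\one}{(I+\Psi)g}_*=0 .
\]
\end{lemma}
\begin{proof}
Let $P$ be the walk on the 1-skeleton and $\mu=\E_{\pi_1}g$. Then $\Psi g=(d-1)Pg-d\mu$, where the first term is absent if $d=1$. Hence $\ip g{\Psi g}_*\le d(\eta\Var_{\pi_1}g-\mu^2)\le\eta\|g\|_*^2$. Next, $\ip h{(I+\Psi)g}_*$ is the covariance of $\sum_{v\in\sigma}h_v$ and $\sum_{v\in\sigma}g_v$. So $I+\Psi$ is self-adjoint and positive semidefinite, which gives the second claim. Taking $h=\one$ gives the third.
\end{proof}

The down operator maps $w:X(j)\to\R$ to $Dw(\tau)=\E_vw(\tau v)$, a function on $X(j-1)$. Its adjoint $U$ averages over the $j$ ways to delete a vertex. Let $M_j=j(I-UD)$ and $M_0=0$. Then
\begin{equation}\label{eq:inf}
\ip w{M_jw}=j\big(\|w\|^2-\|Dw\|^2\big)=\Inf(w).
\end{equation}
The next lemma restates an inequality from \cite{KO20,AL20}. We set $\gamma_{d+1}=0$.

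\begin{lemma}\label{lem:garland}
Let $1\le j\le d$, $w:X(j)\to\R$ and $u=Dw$. Then $(1-\gamma_{d-j+2})\ip u{M_{j-1}u}\le\ip{M_jw}{Uu}$.
\end{lemma}
\begin{proof}
The right side equals $j\ip{w-Uu}{Uu}=j(\|u\|^2-\|Uu\|^2)$. For $j=1$ both sides vanish. For $j\ge2$ and $\tau\in X(j-2)$, let $u_\tau(v)=u(\tau v)$ and let $P_\tau$ be the walk on the 1-skeleton of the link of $\tau$. Expanding the square gives
$\|Uu\|^2=\frac1j\|u\|^2+\frac{j-1}j\E_\tau\ip{u_\tau}{P_\tau u_\tau}$. So the right side is
\[
(j-1)\E_\tau\ip{u_\tau}{(I-P_\tau)u_\tau}\ge(1-\gamma_{d-j+2})(j-1)\E_\tau\Var(u_\tau)=(1-\gamma_{d-j+2})\Inf(u).\qedhere
\]
\end{proof}

\section{From Spectral Independence to Hellinger Contraction}

In this section $(X,\pi)$ is $\eta$-spectrally independent and $C_0=800\kappa$. We prove the following theorem, and derive Theorems \ref{thm:chernoff} and \ref{thm:reverse} along with it.

\begin{theorem}\label{thm:hellinger}
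For every distribution $\nu$ on $X(d)$, the ratios $\rho_v=\P_{\sigma\sim\nu}[v\in\sigma]/p(v)$ satisfy
\[
\sum_vp(v)\big(\sqrt{\rho_v}-1\big)^2\le C_0\KL(\nu\|\pi).
\]
Consequently, for $f:X(d)\to[0,1]$ and every face $\tau$ with $f(\tau)>0$,
\begin{equation}\label{eq:hellinger}
\sum_vp_\tau(v)\left(\sqrt{\frac{f(\tau v)}{f(\tau)}}-1\right)^2\le C_0\log\frac1{f(\tau)}.
\end{equation}
\end{theorem}

We first bound generating functions with nonnegative coefficients. The bound is sharp, by Example \ref{ex:polya}.

\begin{lemma}\label{lem:upper}
Suppose $\eta>0$. For every $y:X(1)\to[0,1/\eta)$,
\[
\E_{\sigma\sim\pi}\prod_{v\in\sigma}(1+y_v)\le\prod_v(1-\eta y_v)^{-p(v)/\eta}.
\]
\end{lemma}
\begin{proof}
We induct on $d$, the case $d=0$ being trivial. Let $Z(y)$ be the left side and let $Z_v(y)$ be the same quantity for the link of $v$, so that $\partial_vZ=p(v)Z_v$. Put
\[
h_v=-\tfrac1\eta\log(1-\eta y_v)\ge0,\qquad F(y)=\log Z(y)-\sum_vp(v)h_v .
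\]
Since $F\to-\infty$ when a coordinate tends to $1/\eta$, it attains its maximum at some $y$. Suppose $F(y)>0$. Then $y\ne0$. If $y_v>0$ then $\partial_vF=0$, that is, $Z_v/Z=(1-\eta y_v)^{-1}=e^{\eta h_v}$. On the other hand, the induction hypothesis and $F(y)>0$ give
\[
\log Z_v\le\sum_up_{\{v\}}(u)h_u=\sum_up(u)h_u+(\Psi h)_v<\log Z+(\Psi h)_v .
\]
So $\eta h_v<(\Psi h)_v$ whenever $h_v>0$. Multiplying by $p(v)h_v$ and summing gives $\eta\|h\|_*^2<\ip h{\Psi h}_*$, contrary to Lemma \ref{lem:psi}.
\end{proof}

Let $W$ be a set of vertices, $p(W)=\sum_{v\in W}p(v)$, and $0\le\theta\le\frac1{4\kappa}$. Apply the lemma with $\kappa$ in place of $\eta$ and with $y=(e^\theta-1)\one_W$. Since $e^\theta-1\le\theta+\theta^2\le\frac54\theta$, and $-\log(1-x)\le x+x^2$ on $[0,\frac12]$, we get
\begin{equation}\label{eq:set}
\log\E\,e^{\theta|\sigma\cap W|}\le(\theta+3\kappa\theta^2)\,p(W).
\end{equation}

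The last step of the proof used $h\ge0$. To allow both signs, we shift the multiplier by a constant and use the fact that all facets have the same size.

\begin{lemma}\label{lem:mgf}
Let $B=80\kappa$ and $c=\frac1{8B}$. For every $z:X(1)\to[-c,c]$,
\[
\log\E_{\sigma\sim\pi}\exp\Big(\sum_{v\in\sigma}z_v\Big)\le\sum_vp(v)\big(z_v+Bz_v^2\big).
\]
\end{lemma}
\begin{proof}
Again we induct on $d$. Let $Z(z)$ be the expectation on the left and $Z_v(z)$ its analogue in the link of $v$. Put $h=z+Bz^2$ and $F(z)=\log Z-\sum_vp(v)h_v$. Let $z$ maximize $F$ on the box, and suppose $F(z)>0$. Then $z\neq0$.

Let $\nu(\sigma)\propto\pi(\sigma)\exp(\sum_{v\in\sigma}z_v)$. Its ratios of marginals are $\rho_v=e^{z_v}Z_v/Z$, and
\[
\partial_vF=p(v)(\rho_v-1-2Bz_v).
\]
This derivative is zero if $|z_v|<c$, nonnegative if $z_v=c$, and nonpositive if $z_v=-c$. Define $r=\sum_{v:z_v=c}\partial_vF\ge0$ and $r'=-\sum_{v:z_v=-c}\partial_vF\ge0$. Since $\sum_vp(v)\rho_v=d=\sum_vp(v)$,
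\begin{equation}\label{eq:mass}
2B\sum_vp(v)z_v=r'-r .
\end{equation}

{\bf A lower bound on $r$.}
As in Lemma \ref{lem:upper}, induction gives $\log Z_v\le\log Z+(\Psi h)_v$. Hence $\log\rho_v\le g_v$, where $g=(I+\Psi)h$. If $z_v>-c$, then $\rho_v\ge1+2Bz_v$ with $|2Bz_v|\le\frac14$, so
\[
g_v\ge2Bz_v-4B^2z_v^2 .
\]
Multiply by $p(v)(c+z_v)$, which is nonnegative and vanishes when $z_v=-c$, and sum over $v$. By Lemma \ref{lem:psi}, the left side becomes $\ip zg_*\le\kappa\|z\|_*\|h\|_*\le2\kappa\|z\|_*^2$. By \eqref{eq:mass} and $c+z_v\le2c$, the right side is at least
\[
c(r'-r)+2B\|z\|_*^2-8B^2c\|z\|_*^2=c(r'-r)+B\|z\|_*^2 .
\]
As $2\kappa\le B/2$, we conclude that
\begin{equation}\label{eq:rlower}
\tfrac B2\|z\|_*^2+cr'\le cr .
\end{equation}

{\bf An upper bound on $r$.}
Using $F(z)>0$ and then \eqref{eq:rlower},
\[
\KL(\nu\|\pi)=\sum_vp(v)\rho_vz_v-\log Z\le\sum_vp(v)(\rho_vz_v-h_v)=c(r+r')+B\|z\|_*^2\le3cr .
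\]
Let $W=\{v:z_v=c\}$. Then $\E_\nu|\sigma\cap W|\ge p(W)+r$ and $c^2p(W)\le\|z\|_*^2$. Fact \ref{fact:info} and \eqref{eq:set}, with $\theta=6c\le\frac1{4\kappa}$, give
\[
6cr\le3cr+108\kappa c^2p(W),\qquad\text{so}\qquad cr\le36\kappa\|z\|_*^2 .
\]
But \eqref{eq:rlower} gives $cr\ge40\kappa\|z\|_*^2>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chernoff}]
Let $\lambda=\min\{s/(2B\|g\|_*^2),\,1/(8B)\}$ and apply Lemma \ref{lem:mgf} to $z=\pm\lambda g$. By Markov's inequality, each tail has probability at most $\exp(-\lambda s+B\lambda^2\|g\|_*^2)\le e^{-\lambda s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hellinger}]
Take $z_v=\frac1{8B}\cdot\frac{\rho_v-1}{\rho_v+1}$. By Fact \ref{fact:info} and Lemma \ref{lem:mgf},
\[
\KL(\nu\|\pi)\ge\sum_vp(v)\big((\rho_v-1)z_v-Bz_v^2\big)\ge\frac7{64B}\sum_vp(v)\frac{(\rho_v-1)^2}{\rho_v+1}\ge\frac1{10B}\sum_vp(v)(\sqrt{\rho_v}-1)^2 .
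\]
For \eqref{eq:hellinger}, apply this in the link of $\tau$ to the distribution with density $f(\tau\cup\cdot)/f(\tau)$ with respect to $\pi_\tau$. Its ratios of marginals are $f(\tau v)/f(\tau)$. Its density is at most $1/f(\tau)$, so its relative entropy is at most $\log(1/f(\tau))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reverse}]
(a) The bound is trivial for $i>d/2$, so let $i\le d/2$. Let $A$ be one of the two tail events, with $\alpha=\pi(A)>0$, and put $x(\tau)=\pi(A\mid\tau)/\alpha$. On $X(j)$, the function $x$ is the density of a random $j$-subset of a random facet of $A$. Let $b_j=\E_{\pi_j}\sqrt x$, so $b_0=1$ and $b_j\le1$. A nonnegative random variable $\rho$ with mean one has $1-\E\sqrt\rho=\frac12\E(\sqrt\rho-1)^2$. So for $j<i$, \eqref{eq:hellinger} and $\sqrt x\log(1/x)\le1$ give
\[
b_j-b_{j+1}\le\frac{C_0}{2(d-j)}\,\E_{\pi_j}\Big[\sqrt x\,\log\frac1{\alpha x}\Big]\le\frac{C_0}d\Big(\log\frac1\alpha+1\Big).
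\]
The means of $g$ under $x\pi_i$ and $\pi_i$ differ by at least $\epsilon$. By Fact \ref{fact:info},
$\epsilon^2\le2(1-b_i)\le\frac{2C_0i}d(\log\frac1\alpha+1)$. Thus $\alpha\le e\cdot\exp(-\epsilon^2d/(2C_0i))$.

(b) We use a varying exponent, as in the semigroup proof of reverse hypercontractivity \cite{MOS13}. By continuity we may assume $f,g>0$. Draw $\sigma\sim\pi$, give its vertices independent exponential clocks of rate one, and let $S_s$ be the set of vertices whose clock has rung by time $s$. This is a Markov chain that moves from $\tau$ to $\tau v$ at rate $p_\tau(v)$. For $s_1=\log\frac1{1-t}$ we have $\ip f{T_tg}=\E f(S_{s_1})g(S_{s_1})$.

Let $\phi(\tau)=f(\tau)g(\tau)$. Fix $\tau$, and put $\rho_v=f(\tau v)/f(\tau)$ and $\rho'_v=g(\tau v)/g(\tau)$. Both have mean one in the link. For $a\ge1$, the inequality $x^{2a}-1\ge2a(x-1)$ and \eqref{eq:hellinger} give
\[
\sum_vp_\tau(v)\big((\rho_v\rho_v')^a-1\big)\ge2a\sum_vp_\tau(v)\big(\sqrt{\rho_v\rho'_v}-1\big)=-a\sum_vp_\tau(v)\big(\sqrt{\rho_v}-\sqrt{\rho'_v}\big)^2\ge2aC_0\log\phi(\tau).
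\]
Take $a(s)=e^{2C_0(s_1-s)}$. Then
\[
\frac{d}{ds}\E\,\phi(S_s)^{a(s)}\ge\big(a'(s)+2C_0a(s)\big)\,\E\big[\phi(S_s)^{a(s)}\log\phi(S_s)\big]=0 .
\]
Comparing $s=s_1$ with $s=0$ proves the claim.
\end{proof}

\section{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replacing $f$ by $\max\{f,\xi\}$ on facets preserves the hypothesis. As $X$ is finite, we may let $\xi\to0$ at the end, so we assume $f>0$. Write $\Gamma=\Gamma_k$ and $L(\tau)=\log(1/f(\tau))\ge0$, and set
\[
\beta=\frac1{400C_0},\qquad\epsilon_j=\sqrt{\frac{\beta C_0}{j(d-j+1)}}=\frac1{20\sqrt{j(d-j+1)}} .
\]
Let $\Lambda_j\ge0$ be the least eigenvalue of $M_j+\beta L$ on functions on $X(j)$, where $L$ acts by multiplication. By hypothesis, $\Lambda_k\le K$. We claim that for $1\le j\le k$,
\begin{equation}\label{eq:step}
\Lambda_j\le\frac j2\quad\Longrightarrow\quad\Lambda_{j-1}\le\frac{e^{4\epsilon_j}}{1-\gamma_{d-j+2}}\,\Lambda_j .
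\end{equation}

Fix such a $j$ and write $\gamma=\gamma_{d-j+2}$. Let $\psi$ be a unit eigenfunction for $\Lambda_j$. Passing to $|\psi|$ does not increase the total influence, so we may take $\psi\ge0$. Let $u=D\psi\ge0$. By \eqref{eq:inf} and $\Inf(\psi)\le\Lambda_j\le j/2$, we have $\|u\|^2\ge\frac12$.

Since $M_j\psi=(\Lambda_j-\beta L)\psi$, Lemma \ref{lem:garland} gives
\[
(1-\gamma)\ip u{M_{j-1}u}\le\Lambda_j\|u\|^2-\beta\,\E_{\tau,v}\big[u(\tau)\psi(\tau v)L(\tau v)\big].
\]
Here $\tau\sim\pi_{j-1}$, and $v$ has law $p_\tau/(d-j+1)$. We also have $\ip u{Lu}=\E_{\tau,v}[u(\tau)\psi(\tau v)L(\tau)]$. With $\rho_\tau(v)=f(\tau v)/f(\tau)$, it follows that
\begin{equation}\label{eq:energy}
(1-\gamma)\ip u{M_{j-1}u}+\beta\ip u{Lu}\le\Lambda_j\|u\|^2+\beta\,\E_\tau\Big[u(\tau)\,\E_v\big[\psi(\tau v)\log\rho_\tau(v)\big]\Big].
\end{equation}

We bound the last term. We have $\log\rho\le2(\sqrt\rho-1)$ and $\E_v\sqrt{\rho_\tau(v)}\le1$, and both $\psi$ and $u$ are nonnegative. So by Cauchy--Schwarz and \eqref{eq:hellinger},
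\[
\E_v\big[\psi(\tau v)\log\rho_\tau(v)\big]\le2\,\E_v\Big[\big(\psi(\tau v)-u(\tau)\big)\big(\sqrt{\rho_\tau(v)}-1\big)\Big]\le2\sqrt{\Var_v\psi(\tau v)}\,\sqrt{\frac{C_0L(\tau)}{d-j+1}} .
\]
Now $\E_\tau\Var_v\psi(\tau v)=\Inf(\psi)/j\le\Lambda_j/j$. By Cauchy--Schwarz over $\tau$, the last term of \eqref{eq:energy} is at most
\[
2\epsilon_j\sqrt{\Lambda_j\cdot\beta\ip u{Lu}}\le\epsilon_j\Lambda_j+\epsilon_j\beta\ip u{Lu}.
\]
Substituting, and using $\|u\|^2\ge\frac12$, we obtain
\[
(1-\gamma)(1-\epsilon_j)\Lambda_{j-1}\|u\|^2\le(1-\gamma)\ip u{M_{j-1}u}+(1-\epsilon_j)\beta\ip u{Lu}\le(1+2\epsilon_j)\Lambda_j\|u\|^2 .
\]
This proves \eqref{eq:step}, because $(1+2\epsilon)/(1-\epsilon)\le e^{4\epsilon}$ for $0\le\epsilon\le\frac12$.

By convexity of the integrand,
\[
\sum_{j=1}^d\frac1{\sqrt{j(d+1-j)}}\le\int_0^{d+1}\frac{dx}{\sqrt{x(d+1-x)}}<3.2,
\]
so $\prod_je^{4\epsilon_j}\le e^{0.64}<2$. Let $m=\min\{k,\lfloor4\Gamma K\rfloor\}$. We apply \eqref{eq:step} for $j=k,k-1,\dots,m+1$ in turn. At each of these levels the previous steps give $\Lambda_j\le2\Gamma K<j/2$, so the hypothesis of \eqref{eq:step} holds. We end with $\Lambda_m\le2\Gamma K$. Since $M_m$ is positive semidefinite, some $\tau\in X(m)$ has
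\[
L(\tau)\le\Lambda_m/\beta\le800\,C_0\Gamma K\le10^6\kappa\Gamma K.\qedhere
\]
\end{proof}

It remains to derive the consequences. For nonzero $f:X(d)\to[0,1]$ let $V_j=\E_{\tau\sim\pi_j}f(\tau)^2$. Then $0<V_0\le\dots\le V_d\le\E f$. The function $w=f/\sqrt{V_k}$ on $X(k)$ has unit norm. By \eqref{eq:inf} and Jensen's inequality,
\begin{equation}\label{eq:test}
\Inf(w)+\E_{\pi_k}\Big[w^2\log\frac1f\Big]\le k\Big(1-\frac{V_{k-1}}{V_k}\Big)+\log\frac{\E f}{V_k}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sse}]
Let $s=1-t$. Since $\ip f{T_tf}\le\max f\cdot\E f$, some facet has $f\ge e^{-K}$. This settles the case $d\le8\kappa K/s^2$, so assume $d$ is larger. Put $a=\lfloor(1-\frac s2)d\rfloor$ and $b=\lfloor(1-\frac s4)d\rfloor$, and note that $b-a\ge sd/8$.

We have $\ip f{T_tf}=\E V_J$ for $J\sim\mathrm{Bin}(d,t)$. By Hoeffding's inequality, $\P[J>a]\le e^{-s^2d/2}\le\frac12e^{-K}$. Hence $V_a\ge\frac12e^{-K}\E f\ge e^{-2K}\E f$. As $V_b\le\E f$, some $k$ with $a<k\le b$ has $\log(V_k/V_{k-1})\le16K/(sd)$. For this $k$, the right side of \eqref{eq:test} is at most $18K/s$.

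Every $\gamma_i$ that appears in $\Gamma_k$ is at most $4\eta/(sd)\le\frac12$, so $\Gamma_k\le e^{8\eta/s}$. Theorem \ref{thm:main} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyper}]
Scale $f$ so that the maximum in the statement is $1$. For $i\ge0$ let $A_i=\{2^i<|f|\le2^{i+1}\}$. Then $\pi(A_i)\le4^{-i}\|f\|_2^2$, and $\pi(A_i\mid\tau)\le4^{-i}R^{2|\tau|}$ for all $\tau$. If $A_i\ne\emptyset$, define $K\ge1$ by $\ip{\one_{A_i}}{T_t\one_{A_i}}=e^{1-K}\pi(A_i)$. Theorem \ref{thm:sse} gives $e^{-CK}\le4^{-i}R^{2CK}$, so $K\ge\theta i$ for some $\theta=\theta(\eta,t,R)>0$.

The operator $T_t$ is a positive semidefinite contraction, and $0\le T_t\one_{A_i}\le1$. So for $q=2+\theta$,
\[
\|T_t\one_{A_i}\|_q^q\le\|T_t\one_{A_i}\|_2^2\le\ip{\one_{A_i}}{T_t\one_{A_i}}\le e^{1-\theta i}4^{-i}\|f\|_2^2 .
\]
By the triangle inequality,
\[
\|T_tf\|_q\le\|f\one_{|f|\le1}\|_q+\sum_{i\ge0}2^{i+1}\|T_t\one_{A_i}\|_q\le\|f\|_2^{2/q}\Big(1+2e^{1/q}\sum_{i\ge0}(2/e)^{\theta i/q}\Big).\qedhere
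\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
First, the complex is $\eta$-spectrally independent for $\eta=\kappa-1$, as observed in \cite{AJKPV24}. Indeed, in a link of co-dimension $k$, let $g$ be a centered unit eigenfunction of the 1-skeleton with eigenvalue $\lambda$. Then $\sum_{v\in\sigma}g(v)$ has variance $k(1+(k-1)\lambda)$ and total influence at most $k$. So $1+(k-1)\lambda\le\kappa$.

Let $f=\one_A$ and $r=\lfloor d/(4\kappa K)\rfloor$. If $r<2\kappa$, then $d=O_\kappa(K)$ and any facet of $A$ will do. Otherwise, average the hypothesis over the links of co-dimension $2r$ to get
\[
V_d-V_{d-2r}\le\kappa\cdot\frac{2r}d\Inf(f)\le\frac{\pi(A)}2 .
\]
So some $k$ with $d-2r<k\le d-r$ has $V_k\ge\pi(A)/2$ and $V_k-V_{k-1}\le\pi(A)/(2r)$. The right side of \eqref{eq:test} is then at most $d/r+1\le9\kappa K$. Each $\gamma_i$ in $\Gamma_k$ is at most $\frac12$, so
\[
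\Gamma_k\le\exp\Big(2\eta\sum_{l=r+1}^{d}\frac1l\Big)\le(d/r)^{2\eta}\le(8\kappa K)^{2\kappa-2}.
\]
Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Obstructions to Stronger Theorems}

Spectral independence is necessary for Lemma \ref{lem:mgf} to hold in all links. Expanding that inequality to second order at $z=0$ gives $\ip z{(I+\Psi)z}_*\le2B\|z\|_*^2$, which is $(2B-1)$-spectral independence. The first example below shows that Lemma \ref{lem:upper} is sharp, and that Theorem \ref{thm:sse} fails for expansion $\omega(1/d)$.

\begin{example}\label{ex:polya}
Draw $\theta\sim\mathrm{Beta}(a,b)$ with $a+b=d/\eta$, and then draw $d$ independent bits with mean $\theta$. This defines a weighted $d$-partite complex. After $j$ bits are fixed, any two remaining bits have correlation $1/(a+b+j+1)$, and this is the second eigenvalue of the link. So $\gamma_k\le\eta/d$ for all $k$.

First fix $a=m/\eta$ and let $d\to\infty$. The number $N$ of ones has mean $m$, and it converges to a Poisson variable whose mean is $\eta$ times a $\mathrm{Gamma}(a)$ variable. Thus $\E(1+y)^N\to(1-\eta y)^{-m/\eta}$, which is the bound of Lemma \ref{lem:upper}.

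Next take $a=b$ and let $d\to\infty$. Standardize the number of ones in a random facet and in its image under $T_{1/2}$. The pair converges to standard Gaussians $Z,Z'$ with correlation $r=\frac{1+\eta}{2+\eta}$. Let $A$ be the set of facets whose standardized count is at least $\sqrt\eta$. Write $Z'=rZ+\sqrt{1-r^2}\,G$, with $G$ an independent standard Gaussian. If $Z\ge\sqrt\eta$ and $G\ge1$, then $Z'\ge\sqrt\eta$. Since $\P[G\ge1]>e^{-2}$, the set $A$ satisfies the hypothesis of Theorem \ref{thm:sse} with $K=2$ for large $d$. Yet its density in the link of any face of bounded size tends to $\P[Z\ge\sqrt\eta]\le e^{-\eta/2}$. Therefore $C(\eta,\frac12)\ge\eta/4$.
\end{example}

\begin{example}
The Hellinger distance in Theorem \ref{thm:hellinger} cannot be replaced by relative entropy. Let $\pi$ be uniform on $N$ facets, with every vertex in at most $\Delta$ of them, and let $\nu$ be a point mass. Then
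\[
\KL(\nu\|\pi)=\log N\qquad\text{and}\qquad\sum_vp(v)\rho_v\log\rho_v\ge d\log(N/\Delta).
\]
Along any bounded degree family the ratio of the two sides tends to $d$, however good the expansion is.
\end{example}

\end{document}
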